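\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Main}{Theorem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Prop]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\YM}{YM}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[The Strong Bogomolov Inequality]{Yang-Mills Energy and the\\ Strong Bogomolov Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
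Let $X$ be a simply connected compact K\"ahler manifold of dimension $n\geq 2$, projective if $n\geq 3$, and let $E$ be a stable sheaf on $X$ of rank $r\geq 2$. We prove that the discriminant of $E$ is at least $c\, r^{n/(n-1)}$, where $c>0$ depends only on $X$ and its K\"ahler class. The exponent is optimal on every projective manifold. The main step is to show that in real dimension four the rank is at most a constant times the Yang-Mills energy. For surfaces this gives the inequality conjectured by Douglas, Reinbacher and Yau, with a corrected constant. Combined with a known reduction, it also gives an inequality of Bayer-Macr\`i-Toda type on every Calabi-Yau threefold with finite fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the critical values of the Yang-Mills functional on a K\"ahler manifold, and with their dependence on the rank of the bundle. In the picture of Atiyah and Bott \cite{AB}, the functional is a Morse function on the space of holomorphic structures, its critical points are direct sums of stable bundles, and its gradient flow recovers the Harder-Narasimhan stratification. On K\"ahler surfaces the description of the critical points goes back to Donaldson \cite{Do}. That of the flow is due to Daskalopoulos and Wentworth \cite{DW}, who showed in particular that the infimum of the functional on an isomorphism class is determined by the Chern classes and the Harder-Narasimhan type. Both results extend to higher dimensions \cite{UY,BS,J,Si}. They do not say which critical levels are occupied, that is, which topological types carry a stable structure. On a Riemann surface of genus at least two all of them do.

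In higher dimensions there is one general constraint. Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq 2$. The \emph{discriminant} of a torsion-free sheaf $E$ of rank $r$ is the number
$$
\Delta(E)=\int_X\bigl(2r\,c_2(E)-(r-1)\,c_1(E)^2\bigr)\wedge\omega^{n-2}\ ,
$$
and Bogomolov's inequality states that $\Delta(E)\geq 0$ if $E$ is stable \cite{Bo,BS}. For a stable bundle, $\Delta(E)/r$ is a fixed multiple of the energy of the trace-free curvature of the Hermitian-Einstein metric. The inequality is therefore strict if $X$ is simply connected and $r\geq 2$, and one would like to know by how much.

The answer is classical when there is a vanishing theorem. On a del Pezzo or K3 surface the trace-free endomorphisms of a stable bundle have no $H^2$, and Riemann-Roch gives $\Delta(E)\geq\chi(\OO_X)(r^2-1)$. For the projective plane the complete list of stable types was found by Dr\'ezet and Le Potier \cite{DL}. In the same spirit, an irreducible $SU(r)$ instanton on the round four-sphere has charge at least $r/2$ \cite{AHS}. Douglas, Reinbacher and Yau \cite{DRY} conjectured a \emph{strong Bogomolov inequality} $\Delta(E)\geq r^2c_2(X)/12$ for nonrigid stable bundles on simply connected surfaces with ample or trivial canonical class. With this constant the conjecture is false \cite{CM,N}, which leaves the question of whether any positive constant will do.

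The same question arises in the theory of Bridgeland stability. Improvements of Bogomolov's inequality on special varieties were obtained by Li \cite{Li1}, Koseki \cite{Ks}, and Feyzbakhsh, Koseki, Liu and Rekuski \cite{FKLR}. Fu, Li and Zhao \cite{FLZ} conjectured that on every regular surface there is such an improvement at all small nonzero slopes. Dell \cite{De} found counterexamples with infinite fundamental group.

We determine here the true order of growth of the smallest discriminant, in every dimension.

\begin{Main}[Main Theorem]\label{T:main}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq2$, assumed projective if $n\geq 3$.
\begin{enumerate}
\item If $\pi_1(X)$ is finite, there is $c=c(X,\omega)>0$ such that every stable torsion-free sheaf $E$ of rank $r>|\pi_1(X)|^{1/2}$ satisfies
$$
\Delta(E)\geq c\, r^{n/(n-1)}\ .
$$
\item If $X$ is projective, there are a constant $C$ and stable reflexive sheaves of arbitrarily large rank $r$ with $\Delta\leq C\,r^{n/(n-1)}$.
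\item If $X$ is projective and $\pi_1(X)$ has arbitrarily large finite quotients, there are such sheaves with $\Delta\leq C\,r$.
\end{enumerate}
\end{Main}

Thus a quadratic inequality $\Delta\geq c\,r^2$ holds on every simply connected K\"ahler surface, and on no projective manifold of higher dimension. Among projective manifolds with residually finite fundamental group, the validity of (1) in large rank characterizes those with $\pi_1(X)$ finite. It also follows that the conjecture of Fu, Li and Zhao holds for surfaces with finite fundamental group, and that on manifolds with finite fundamental group the boundedness of stable bundles with $c_1=0$ needs no bound on the rank (Cor.\ \ref{C:consequences}).

The source of the inequality is an estimate in gauge theory. For a unitary connection $D$, let $\YM(D)$ be the square of the $L^2$ norm of its curvature.

\begin{Main}[Energy and Rank]\label{T:energy}
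Let $M$ be a closed simply connected Riemannian four-man\-i\-fold. There is a constant $C$, depending only on $M$, such that the following holds for every hermitian vector bundle $V\to M$, of any rank, with a unitary connection $D$.
\begin{enumerate}
\item If $D$ is Yang-Mills, then $(V,D)$ is the orthogonal sum of a trivial connection and a connection of rank at most $C\YM(D)$.
\item If $M$ is a K\"ahler surface and $D$ is integrable, then there is a holomorphic splitting $(V,D'')\cong\OO^{\oplus a}\oplus V'$ with $\rk V'\leq C\YM(D)$.
\end{enumerate}
\end{Main}

In particular, for \emph{any} metric on a simply connected four-manifold, the charge of an irreducible $SU(r)$ instanton is at least a constant times $r$.

Let us describe the proof and the plan of the paper. Section \ref{S:prelim} collects what we need from \cite{DW} and \cite{BS}. The difficulty in Thm.\ \ref{T:energy} is that the energy is small only in comparison with the rank. It may be arbitrarily large, so the usual $\varepsilon$-regularity and compactness theorems do not apply. We count eigenvalues instead.

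In Section \ref{S:eigen} we show that a bundle of rank $r$ has $r-C\YM(D)$ independent sections which are almost parallel. This is an averaged, Hilbert-Schmidt analogue of Gromov's observation that almost flat bundles on a simply connected manifold are trivial \cite{Gr}. We also show that a Laplacian on one-forms with values in the bundle has at most $C\YM(D)$ small eigenvalues. Here we use the Cwikel-Lieb-Rozenblum inequality, which in dimension four involves exactly the $L^2$ norm of the curvature. That inequality was applied to the Yang-Mills index, for a fixed structure group, by Gursky, Kelleher and Streets \cite{GKS}. The fact that its constant can be taken independent of the rank is due, in Euclidean space, to Hundertmark \cite{Hu}.

The two counts are compared in Section \ref{S:four}. Differentiation takes an eigensection with small \emph{nonzero} eigenvalue to a one-form with the same eigenvalue, so most of the small eigenvalues must be zero. This proves Thm.\ \ref{T:energy}, and the Main Theorem for surfaces follows by taking $V=\End E$. In Section \ref{S:main} we restrict to a surface in $X$ and bound the obstructions to lifting endomorphisms back to $X$. Each step up in dimension costs one power of the energy, which accounts for the exponent.

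Although the quadratic inequality fails on threefolds, a part of it survives. We prove the following in Section \ref{S:three}.

\begin{Main}[Threefolds]\label{T:three}
Let $X$ be a projective threefold with finite fundamental group, and $H$ an ample class. For every $A>0$ there is $\varepsilon>0$ such that every $H$-semistable torsion-free sheaf $E$ with $|H^2\cdot c_1(E)|\leq\varepsilon\rk E$ satisfies
$$
H\cdot \ch_2(E)\leq -A\,|H^2\cdot c_1(E)|\ .
$$
\end{Main}

For Calabi-Yau threefolds, this is the hypothesis to which a modified form of the conjecture of Bayer, Macr\`i and Toda \cite{BMT} is reduced in \cite{FKLR}. That form of the conjecture therefore holds whenever the fundamental group is finite (Cor.\ \ref{C:bmt}).

\section{Preliminaries}\label{S:prelim}

\subsection{Stability and Energy}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq2$, and set $\nu=\int_X\omega^n$. For a torsion-free sheaf $V$ of rank $r$ we write
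$$
\deg V=\int_X c_1(V)\wedge\omega^{n-1}\ ,\qquad \mu(V)=\frac{\deg V}{r}\ ,\qquad
q(V)=\int_X\ch_2(V)\wedge\omega^{n-2}\ .
$$
Stability always means slope stability. Let $\mu_1\geq\cdots\geq\mu_r$ be the slopes of the Harder-Narasimhan factors of $V$, each repeated according to its rank. We call
\begin{equation}\label{E:e}
e(V)=\frac1\nu\sum_{i=1}^r\mu_i^2-q(V)
\end{equation}
the \emph{energy} of $V$. It is additive on direct sums. It also equals the sum of the energies of the stable factors in a Harder-Narasimhan-Seshadri filtration of $V$.

If $V$ is semistable of slope $\mu$, then Bogomolov's inequality and the Hodge index theorem give
\begin{equation}\label{E:bog}
0\leq\frac{\Delta(V)}{r}\leq \frac{r\mu^2}{\nu}-2q(V)\leq 2e(V)\ .
\end{equation}
Hence $e\geq0$ for all torsion-free sheaves. Passing from $V$ to $V^{\ast\ast}$ preserves stability, does not decrease $q$, and does not increase $\Delta$.

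\subsection{Yang-Mills Connections}

For a linear map $B$ between hermitian spaces we set $|B|^2=\tr B^\ast B$. It is important that this is \emph{not} divided by the dimension. The norm in $\YM(D)=\Vert F_D\Vert^2$ is defined accordingly, and $\Vert\cdot\Vert$ always denotes an $L^2$ norm. The letter $C$ stands for constants which may change from line to line, but which never depend on the bundle, its rank, or the connection.

\begin{Thm}[{\cite[Cor.\ 2.22 and Thm.\ 3.11]{DW}}]\label{T:DW}
Let $V$ be a holomorphic bundle on a compact K\"ahler surface. The infimum of $\YM(D)$, taken over the Chern connections of all hermitian metrics on $V$, is $8\pi^2e(V)$.
\end{Thm}

By using the induced metrics on $V^\ast$ and $\End V$, we obtain on a surface
\begin{equation}\label{E:end}
e(V^\ast)=e(V)\ ,\qquad e(\End V)\leq 2\rk(V)\,e(V)\ .
\end{equation}

\begin{Thm}[{\cite{BS}; see also \cite[\S3]{SW}}]\label{T:BS}
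A reflexive sheaf $V$ on a compact K\"ahler manifold is polystable if and only if it has a Hermitian-Einstein metric with square integrable curvature on the open set where it is locally free. The Chern-Weil integrals of such a metric compute $\deg V$ and $q(V)$.
\end{Thm}

The energy of this metric is $c_1'\,r\mu^2-c_2'\,q(V)$ for positive constants $c_1',c_2'$ depending only on $n$ and $\nu$. By \eqref{E:e} and \eqref{E:bog}, therefore,
\begin{equation}\label{E:BS}
\YM(D)\leq C\,e(V)\ .
\end{equation}
Thm.\ \ref{T:BS} also shows that polystability of reflexive sheaves is preserved by finite unramified pull-back, by tensoring with a unitary flat bundle, and by passing to the sheaf $\End V$.

Finally, let $D=D'+D''$ be an integrable unitary connection on a bundle $V$ over a K\"ahler surface. The Dolbeault Laplacian on $\Lambda^{p,q}\otimes V$ satisfies the Weitzenb\"ock formula
\begin{equation}\label{E:weitz}
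2\square=\nabla^\ast\nabla+R+W(F_D)\ .
\end{equation}
Here $R$ is an endomorphism of $\Lambda^{p,q}$ determined by the metric on the surface, and $W(F_D)$ is a hermitian endomorphism given by a universal linear expression in $F_D$. In particular, $\Vert W(F_D)\Vert^2\leq C\YM(D)$.

\section{Eigenvalue Estimates Independent of the Rank}\label{S:eigen}

Throughout this section $M$ is a closed connected Riemannian four-manifold, and eigenvalues are counted with multiplicity. Our goal is the following pair of estimates.

\begin{Thm}\label{T:eigen}
Suppose that $M$ is simply connected.
\begin{enumerate}
\item For every $\varepsilon>0$ there is $C_\varepsilon$ such that any hermitian bundle $V$ with a unitary connection $D$ has a space of sections $T$ with
$$
\dim T\geq \rk V-C_\varepsilon\YM(D)\ ,\qquad \Vert Ds\Vert^2\leq\varepsilon\Vert s\Vert^2\quad\text{for all } s\in T\ .
$$
\item Fix a hermitian bundle $\Sigma$ with a unitary connection and a hermitian endomorphism $R$, and assume that $\nabla^\ast\nabla+R$ is strictly positive on $\Sigma$. Then there are $\delta>0$ and $C$ with the following property. For any $(V,D)$ and any hermitian endomorphism $W$ of $\Sigma\otimes V$, the operator $\nabla^\ast\nabla+R+W$ on $\Sigma\otimes V$ has at most $C(\YM(D)+\Vert W\Vert^2)$ eigenvalues $\leq\delta$.
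\end{enumerate}
\end{Thm}

\subsection{The Cwikel-Lieb-Rozenblum Inequality}

Let $U\to M$ be any hermitian bundle with a unitary connection $\nabla$. The \emph{density} of sections $\beta_1,\ldots,\beta_N$ is the nonnegative endomorphism $\rho$ of $U$ defined by
$$
\la\rho(x)\xi,\xi\ra=\sum_i|\la\beta_i(x),\xi\ra|^2\ ,\qquad \xi\in U_x\ .
$$
For any endomorphism $W$ we then have $\sum_i\la W\beta_i,\beta_i\ra_{L^2}=\int_M\tr(W\rho)$.

\begin{Lem}\label{L:density}
Let $B\geq-b$ be a hermitian endomorphism of $U$, where $b\geq0$, and let $\lambda\geq1$. The density of any orthonormal family of eigensections of $\nabla^\ast\nabla+B$ with eigenvalues $\leq\lambda$ satisfies $\rho\leq C\lambda^2\,{\bf I}_U$, where $C$ depends only on $M$ and $b$.
\end{Lem}

\begin{proof}
Let $K_t$ be the heat kernel of the operator and $k_t$ the scalar heat kernel of $M$. By Kato's inequality \cite{HSU}, the operator norm of $K_t(x,x)$ is at most $\exp(bt)k_t(x,x)$, which is at most $Ct^{-2}$ for $t\leq1$. The eigenfunction expansion gives $\rho(x)\leq\exp(\lambda t)K_t(x,x)$. Take $t=1/\lambda$.
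\end{proof}

The next proof follows the method of Rumin \cite{R}, as applied to matrix potentials by Frank \cite{Fr}. We include it because the nature of the constant is essential.

\begin{Prop}\label{P:clr}
There is a constant $C$, depending only on $M$, with the following property. If $W$ is a hermitian endomorphism of $U$ and
$$
\Vert\nabla\beta\Vert^2+\Vert\beta\Vert^2\leq\la W\beta,\beta\ra_{L^2}
$$
for all $\beta$ in an $N$-dimensional space of smooth sections, then $N\leq C\Vert W\Vert^2$.
\end{Prop}

\begin{proof}
Let $P=\nabla^\ast\nabla+1$, with orthonormal eigensections $\phi_l$ and eigenvalues $\lambda_l\geq1$. Let $\Pi_\lambda$ be the projection onto the span of those with $\lambda_l\leq\lambda$. Applying Lemma \ref{L:density} on dyadic intervals, we find for all $\lambda>0$ and all unit vectors $\xi\in U_x$ that
$$
\sum_{\lambda_l\leq\lambda}\lambda_l^{-1}|\la\phi_l(x),\xi\ra|^2\leq C_1\lambda\ .
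$$
The left hand side is the squared norm of the functional $\beta\mapsto\la\Pi_\lambda\beta(x),\xi\ra$ with respect to the inner product $\la P\,\cdot,\cdot\ra_{L^2}$.

Choose a basis $\beta_1,\ldots,\beta_N$ of the given space which is orthonormal for this inner product, and let $\rho$ be its density. Bessel's inequality gives $\sum_i|\la\Pi_\lambda\beta_i(x),\xi\ra|^2\leq C_1\lambda$. If $\xi$ is a unit eigenvector of $\rho(x)$ with eigenvalue $a$, the triangle inequality in $\CC^N$ then gives
$$
\sum_i|\la(1-\Pi_\lambda)\beta_i(x),\xi\ra|^2\geq\bigl(\sqrt a-\sqrt{C_1\lambda}\,\bigr)_+^2\ .
$$
The integral of the right hand side over $\lambda>0$ is $a^2/(6C_1)$. Summing over an eigenbasis of $\rho(x)$ and integrating over $M$, we get
$$
N=\sum_i\la P\beta_i,\beta_i\ra_{L^2}=\int_0^\infty\sum_i\Vert(1-\Pi_\lambda)\beta_i\Vert^2\,d\lambda\geq\frac{\Vert\rho\Vert^2}{6C_1}\ .
$$
By hypothesis, $N\leq\int_M\tr(W\rho)\leq\Vert W\Vert\,(6C_1N)^{1/2}$. Hence $N\leq 6C_1\Vert W\Vert^2$.
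\end{proof}

\subsection{An Approximate Trivialization}

The fundamental group enters through the next result. The map it produces need not be invertible.

\begin{Prop}\label{P:frame}
Suppose that $M$ is simply connected. For any hermitian bundle $V$ of rank $r$ with a unitary connection $D$, there is a smooth bundle map $\Phi:M\times\CC^r\to V$, of operator norm at most one at every point, such that
\begin{equation}\label{E:frame}
\int_M\bigl(|D\Phi|^2+r-|\Phi|^2\bigr)\,dvol\leq C\YM(D)\ .
\end{equation}
\end{Prop}

\begin{proof}
Write $F=F_D$. We first prove the estimate with $\int_M|F|^2\,d\mathfrak m$ on the right hand side, for a finite measure $\mathfrak m$ which does not depend on $(V,D)$.

Let $\gamma(s,\cdot)$ be a family of paths with a fixed initial point, and let $\tau_s$ be parallel transport along $\gamma(s,\cdot)$. Up to sign, the covariant derivative of $\tau_s$ in $s$ is the integral over $t$ of $F(\partial_s\gamma,\partial_t\gamma)$, composed on both sides with parallel transports. The norm $|\cdot|$ is invariant under unitary maps, so
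\begin{equation}\label{E:stokes}
|D_s\tau_s|\leq\int_0^1|F(\partial_s\gamma,\partial_t\gamma)|\,dt\ .
\end{equation}

Fix a point $x_0$, a finite cover of $M$ by small geodesically convex balls $B_i$ with centers $x_i$, and paths from $x_0$ to each $x_i$. Denote the short geodesic from $x$ to $y$ by $[x,y]_t$, $0\leq t\leq1$. Identify $V_{x_0}$ isometrically with $\CC^r$. For $x\in B_i$, let $u_i(x):\CC^r\to V_x$ be parallel transport along the chosen path to $x_i$ followed by the geodesic to $x$. By \eqref{E:stokes},
$$
|Du_i|(x)\leq C\int_0^1|F|([x_i,x]_t)\,dt\ .
$$
Whenever $B_i\cap B_j\neq\emptyset$, fix a point $x_{ij}$ in the intersection. Since $M$ is simply connected, we may also fix a piecewise smooth homotopy $\gamma_{ij}$, relative to the endpoints, between the two paths which define $u_i(x_{ij})$ and $u_j(x_{ij})$. Then \eqref{E:stokes} and the convexity of $B_i\cap B_j$ give, for $x\in B_i\cap B_j$,
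$$
|u_i-u_j|(x)\leq C\int_{[0,1]^2}|F|\circ\gamma_{ij}+C\int_0^1\bigl(|Du_i|+|Du_j|\bigr)([x_{ij},x]_t)\,dt\ .
$$
Now square these inequalities, apply Cauchy-Schwarz, and integrate in $x$. Each resulting term is the integral of $|F|^2$ against the image of a fixed finite measure under a fixed map to $M$. Thus, for a fixed finite measure $\mathfrak m$,
\begin{equation}\label{E:measure}
\sum_i\int_{B_i}|Du_i|^2+\sum_{i,j}\int_{B_i\cap B_j}|u_i-u_j|^2\leq\int_M|F|^2\,d\mathfrak m\ .
\end{equation}

Let $\{\chi_i\}$ be a partition of unity subordinate to the cover, and set $\Phi=\sum\chi_iu_i$. This is a convex combination of isometries, so its operator norm is at most one. Moreover,
$$
r-|\Phi|^2=\tfrac12\sum_{i,j}\chi_i\chi_j|u_i-u_j|^2\ ,\qquad
D\Phi=\sum_i\chi_iDu_i+\sum_{i,j}\chi_j\,d\chi_i\otimes(u_i-u_j)\ .
$$
By \eqref{E:measure}, the left hand side of \eqref{E:frame} is at most $C\int_M|F|^2\,d\mathfrak m$.

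The measure $\mathfrak m$ is singular, and we remove this defect by averaging. Choose vector fields $\xi_1,\ldots,\xi_l$ which span every tangent space of $M$. For $a\in\RR^l$, let $f_a$ be the time one flow of $\sum a_i\xi_i$. On a small closed ball about $0\in\RR^l$, the map $a\mapsto f_a(x)$ is a submersion for every $x$. Let $\psi$ be a smooth probability density supported in the interior of this ball. Its image under $a\mapsto f_a(x)$ has a density on $M$ which is bounded uniformly in $x$. Therefore
$$
\int\psi(a)\int_M|f_a^\ast F|^2\,d\mathfrak m\,da\leq C\YM(D)\ .
$$
For some $a$ in the ball the inner integral is at most $C\YM(D)$. Apply the construction above to $f_a^\ast(V,D)$, and carry the result back by $f_a^{-1}$. Since the maps $f_a$ are uniformly bi-Lipschitz, this proves \eqref{E:frame}.
\end{proof}

\subsection{Proof of Thm.\ \ref{T:eigen}}

Let $\Phi$ be as in Prop.\ \ref{P:frame}. For part (1), consider the hermitian form on $\CC^r$ given by
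$$
v\longmapsto\Vert D(\Phi v)\Vert^2+\varepsilon\bigl(\vol(M)|v|^2-\Vert\Phi v\Vert^2\bigr)\ .
$$
It is nonnegative, and by \eqref{E:frame} its trace is at most $C(1+\varepsilon)\YM(D)$. It therefore has at most $C_\varepsilon\YM(D)$ eigenvalues $\geq\varepsilon\vol(M)$. Every nonzero $v$ in the span of the remaining eigenvectors satisfies $\Vert D(\Phi v)\Vert^2<\varepsilon\Vert\Phi v\Vert^2$. In particular $\Phi$ is injective on this span, and we take $T$ to be its image.

For part (2), use the positivity of $\nabla^\ast\nabla+R$ to choose $0<\delta<1/4$ such that
\begin{equation}\label{E:delta}
(1-2\delta)\nabla^\ast\nabla+R\geq3\delta\qquad\text{on }\Sigma\ .
\end{equation}
On $\Sigma\otimes V$ we write $\nabla^\ast\nabla+R+W-\delta=L_1+L_2$, where
$$
L_1=(1-\delta)\nabla^\ast\nabla+R-2\delta\ ,\qquad L_2=\delta(\nabla^\ast\nabla+1)+W\ .
$$
By the min-max principle, the number of nonpositive eigenvalues of $L_1+L_2$ is at most the sum of the corresponding numbers for $L_1$ and $L_2$. For $L_2$ this number is at most $C\Vert W\Vert^2$, by Prop.\ \ref{P:clr}.

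Let $\beta_1,\ldots,\beta_N$ be orthonormal eigensections of $L_1$ with nonpositive eigenvalues. They are eigensections of $\nabla^\ast\nabla+(1-\delta)^{-1}R$ with eigenvalues at most one. By Lemma \ref{L:density}, their density satisfies $\rho\leq C\,{\bf I}$. Define a nonnegative endomorphism of $V$ by
$$
Z=\sum_{l=1}^4(D_l\Phi)(D_l\Phi)^\ast+{\bf I}_V-\Phi\Phi^\ast\ ,
$$
where the derivatives are taken along an orthonormal frame. Then $\int_M\tr Z\leq C\YM(D)$ by \eqref{E:frame}.

Let $\beta$ be one of the $\beta_i$. Then $\Phi^\ast\beta$ is a section of $\Sigma\otimes\CC^r$, with $\nabla(\Phi^\ast\beta)=\Phi^\ast\nabla\beta+(D\Phi^\ast)\beta$. Since $\Phi^\ast$ is a contraction, and since $R$ and $\Phi$ act on different tensor factors,
\begin{align*}
(1-2\delta)\Vert\nabla(\Phi^\ast\beta)\Vert^2&\leq(1-\delta)\Vert\nabla\beta\Vert^2+C\Vert(D\Phi^\ast)\beta\Vert^2\ ,\\
\la(R-3\delta)\Phi^\ast\beta,\Phi^\ast\beta\ra_{L^2}&\leq\la(R-3\delta)\beta,\beta\ra_{L^2}+C\la({\bf I}_V-\Phi\Phi^\ast)\beta,\beta\ra_{L^2}\ .
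\end{align*}
The sum of the left hand sides is nonnegative by \eqref{E:delta}. Hence
$$
0\leq\la L_1\beta,\beta\ra_{L^2}-\delta+C\la Z\beta,\beta\ra_{L^2}\leq-\delta+C\la Z\beta,\beta\ra_{L^2}\ .
$$
Summing over the $\beta_i$, we obtain
$$
\delta N\leq C\int_M\tr\bigl(({\bf I}_\Sigma\otimes Z)\rho\bigr)\leq C\int_M\tr Z\leq C\YM(D)\ .
$$
This proves the theorem.\qed

\section{Energy and Rank in Dimension Four}\label{S:four}

In this section we prove Thm.\ \ref{T:energy}. We then derive two facts about bundles on surfaces which are needed in higher dimensions.

\subsection{Proof of Thm.\ \ref{T:energy}}

Suppose first that $D$ is Yang-Mills. Let $s$ be a section with $D^\ast Ds=\lambda s$, and put $\beta=Ds$. Then $D^\ast\beta=\lambda s$ and $d_D\beta=Fs$. In an orthonormal frame, the equation $d_D^\ast F=0$ gives $(d_D^\ast(Fs))_j=-\sum_iF_{ij}\beta_i$. The Weitzenb\"ock formula for one-forms is
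$$
\bigl((d_Dd_D^\ast+d_D^\ast d_D)\beta\bigr)_j=(\nabla^\ast\nabla\beta+\Ric\beta)_j+\sum_iF_{ij}\beta_i\ .
$$
Combining these, we find
$$
(\nabla^\ast\nabla+\Ric+W)\beta=\lambda\beta\ ,\qquad\text{where }(W\beta)_j=2\sum_iF_{ij}\beta_i\ .
$$
Because $b_1(M)=0$, the operator $\nabla^\ast\nabla+\Ric$ is strictly positive on $\Sigma=T^\ast M\otimes\CC$. Let $\delta$ be given by Thm.\ \ref{T:eigen} (2). The map $s\mapsto Ds$ is injective on eigenspaces with $\lambda\neq0$, so $D^\ast D$ has at most $C\YM(D)$ eigenvalues in $(0,\delta]$. By Thm.\ \ref{T:eigen} (1) and min-max, it has at least $\rk V-C\YM(D)$ eigenvalues in $[0,\delta]$. Thus $V$ has at least $\rk V-C\YM(D)$ independent parallel sections. They span a trivial parallel subbundle, and its orthogonal complement is parallel. This proves part (1).

Now suppose that $M$ is K\"ahler and $D$ is integrable. Since $H^{0,1}(M)=0$, Thm.\ \ref{T:eigen} (2) applies to the operator \eqref{E:weitz} with $\Sigma=\Lambda^{0,1}$. Again let $\delta$ be the resulting constant. As $D''$ commutes with $\square$, the operator $2(D'')^\ast D''$ on sections of $V$ has at most $C\YM(D)$ eigenvalues in $(0,\delta]$. The same statement for $V^\ast$ gives, after conjugation, the same bound for $2(D')^\ast D'$ on $V$.

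Take $T$ as in Thm.\ \ref{T:eigen} (1), with $\varepsilon=\delta/32$. Let $T_0\subset T$ be the subspace orthogonal to all eigensections of these two operators with eigenvalues in $(0,\delta]$. Then $\dim T_0\geq\rk V-C\YM(D)$. Let $\Pi'$ and $\Pi''$ be the orthogonal projections onto $\ker D'$ and $\ker D''$. For $s\in T_0$,
$$
\delta\Vert s-\Pi''s\Vert^2\leq2\Vert D''s\Vert^2\leq\frac{\delta}{16}\Vert s\Vert^2\ ,
$$
and similarly for $\Pi'$. Both projections thus move $s$ by at most $\Vert s\Vert/4$, and so
$$
\operatorname{Re}\la\Pi''s,\Pi's\ra_{L^2}\geq\tfrac12\Vert s\Vert^2\ .
$$
Hence the $L^2$ pairing between $\ker D''$ and $\ker D'$ has rank $a\geq\dim T_0$.

The hermitian metric identifies $\ker D'$, conjugate linearly, with $H^0(V^\ast)$. The pointwise pairing of holomorphic sections of $V$ and $V^\ast$ is constant. So the natural pairing $H^0(V)\times H^0(V^\ast)\to\CC$ has rank $a$. Choosing dual families of sections gives holomorphic maps $\OO^{\oplus a}\to V\to\OO^{\oplus a}$ whose composition is the identity. This proves part (2).\qed

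\medskip
Taking the infimum over hermitian metrics and using Thm.\ \ref{T:DW}, we obtain a purely holomorphic statement.

\begin{Cor}\label{C:split}
Let $S$ be a simply connected compact K\"ahler surface. There is a constant $C_0$ such that every holomorphic bundle $V\to S$, stable or not, has a trivial direct summand of rank at least $\rk V-C_0\,e(V)$.
\end{Cor}

\subsection{Endomorphisms and Negative Twists}

\begin{Lem}\label{L:line}
Let $S$ and $C_0$ be as in Cor.\ \ref{C:split}. Let $E\to S$ be a holomorphic bundle of rank $r$ with $e(\End E)\leq rk$, where $C_0k<r/2$. Then there are a line bundle $L$ and a bundle $G$, possibly zero, such that
$$
E\cong L\otimes(\OO^{\oplus a}\oplus G)\ ,\qquad\rk G\leq C_0k\ ,\qquad e(G)\leq k\ .
$$
\end{Lem}

\begin{proof}
By Cor.\ \ref{C:split}, the form $\tr(\phi\psi)$ on the algebra $H^0(\End E)$ has rank at least $r^2-C_0rk$. Write $E=\bigoplus E_i^{\oplus m_i}$, with the $E_i$ indecomposable and pairwise nonisomorphic. The radical of the algebra lies in the kernel of the form, and the quotient by the radical has dimension $\sum m_i^2\leq r\max m_i$. So some $m_i$ is at least $r-C_0k>r/2$. This forces $\rk E_i=1$. Take $L=E_i$ and $a=m_i$. Then
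\begin{equation}\label{E:decomp}
\End E\cong\OO^{\oplus a^2}\oplus G^{\oplus a}\oplus(G^\ast)^{\oplus a}\oplus\End G\ .
\end{equation}
Since $e$ is additive and nonnegative, \eqref{E:end} gives $2a\,e(G)\leq rk$.
\end{proof}

\begin{Prop}\label{P:twists}
Let $S$ be a smooth surface in projective space, with the Fubini-Study form $\omega$ representing $c_1(\OO(1))$. For each integer $l\geq0$ there is a constant $C$ such that every holomorphic bundle $V\to S$ satisfies
$$
\sum_{j\geq1}j^l\,h^1(V(-j))\leq C\,e(V)^{l+2}\ .
$$
\end{Prop}

\begin{proof}
Choose a hermitian metric on $V^\ast$, with Chern connection $D$ and curvature $F$. Let $j\geq1$, and let $\beta$ be a harmonic $(2,i)$-form with values in $V^\ast(j)$, where $i=1$ or $2$. The Bochner-Kodaira-Nakano identity gives
$$
2\pi j\Vert\beta\Vert^2\leq-\la[\sqrt{-1}F,\Lambda]\beta,\beta\ra_{L^2}\ ,
$$
while \eqref{E:weitz} gives
$$
\Vert\nabla\beta\Vert^2+\Vert\beta\Vert^2\leq Cj\Vert\beta\Vert^2-\la W(F)\beta,\beta\ra_{L^2}\ .
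$$
Together these show that the harmonic forms satisfy the hypothesis of Prop.\ \ref{P:clr}, with a potential which is independent of $j$ and has squared norm at most $C\YM(D)$. Put $B=K_S\otimes V^\ast$. By Thm.\ \ref{T:DW} there is an integer $N\leq C\,e(V)$ such that
$$
h^1(B(j))\leq N\ ,\qquad h^2(B(j))\leq N\qquad\text{for all }j\geq1\ .
$$
By Serre duality, $h^1(V(-j))=h^1(B(j))$. It is thus enough to show that $H^1(B(j))=0$ for $j\geq3N+2$. Indeed, the sum in the statement is then zero if $N=0$, and at most $N(5N)^{l+1}$ otherwise.

For this we use Mumford's argument \cite[Lecture 14]{Mu}. Let $Y$ be a smooth hyperplane section of $S$. The restriction sequence gives $h^1(B|_Y(2))\leq2N$. On a curve, twisting a bundle by $\OO(1)$ strictly decreases $h^1$ unless it is already zero. Hence $H^1(B|_Y(j))=0$ for $j\geq2N+2$.

It follows that for $j\geq2N+3$ the map $H^1(B(j-1))\to H^1(B(j))$ is surjective. If it is also injective, then $H^0(B(j))\to H^0(B|_Y(j))$ is surjective. Since $B|_Y$ is $j$-regular, the latter map then remains surjective for all larger $j$. So $h^1(B(j))$ is constant from that point on, and it is zero by Serre vanishing. Therefore $h^1(B(j))$, which is at most $N$ at $j=2N+2$, decreases strictly until it vanishes.
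\end{proof}

\begin{Rem}\label{R:uniform}
The constants in Cor.\ \ref{C:split} and Prop.\ \ref{P:twists} can be chosen the same for all K\"ahler structures in a $C^\infty$ neighborhood of a given one. Indeed, Prop.\ \ref{P:frame} for one metric implies it for all uniformly equivalent metrics. The only other quantities used were the volume, a bound on the curvature, the bound $k_t(x,x)\leq Ct^{-2}$ (see \cite{LY}), and the lowest eigenvalue of $\square$ on scalar $(0,1)$-forms. All of these are locally uniformly controlled.
\end{Rem}

\section{Proof of the Main Theorem}\label{S:main}

We first prove the lower bound, and then construct the examples.

\subsection{Restriction to a Surface}

\begin{Lem}\label{L:slice}
Let $X$ be a simply connected projective manifold of dimension $n\geq3$, with a K\"ahler form $\omega$ and a very ample line bundle $\OO(1)$. There is a constant $C$ with the following property. Given a polystable reflexive sheaf $V$ and an analytic set $Z$ of codimension at least three, there is a chain of smooth hyperplane sections $X=X_n\supset\cdots\supset X_2=S$ such that:
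\begin{enumerate}
\item each $V_p=V|_{X_p}$ is reflexive, the equation of $X_{p-1}$ is a nonzerodivisor on $V_p$, and $S$ avoids $Z$ and the singular set of $V$;
\item $e(V|_S)\leq C\,e(V)$, where $S$ carries the Fubini-Study form;
\item $S$ is simply connected, and the constants in Cor.\ \ref{C:split} and in Prop.\ \ref{P:twists}, for $l=n-3$, are at most $C$.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix $n-2$ sections of $\OO(1)$ which cut out a chain of smooth submanifolds. Let $\mathcal B$ be a small closed ball about this point of $H^0(\OO(1))^{n-2}$, and let $S_b$ be the surface defined by $b\in\mathcal B$. Property (3) holds for all $b$, by the Lefschetz theorem and Remark \ref{R:uniform}. Property (1) holds for almost all $b$ (cf.\ \cite[Cor.\ 1.1.14]{HL}).

Let $F$ be the curvature of the Hermitian-Einstein metric on $V$. Since $\OO(1)$ has no base points, the projection from $\{(b,x):x\in S_b\}$ to $X$ is a submersion. Fubini's theorem and \eqref{E:BS} give
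$$
\int_{\mathcal B}\Bigl(\int_{S_b}|F|^2\Bigr)\,db\leq C\int_X|F|^2\leq C\,e(V)\ .
$$
So the restricted metric on $V|_{S_b}$ has Yang-Mills energy at most $C\,e(V)$ for all $b$ in a set of positive measure. For such $b$, property (2) follows from Thm.\ \ref{T:DW}.
\end{proof}

\begin{Lem}\label{L:lift}
In the situation of Lemma \ref{L:slice},
$$
h^0(V|_S)\leq h^0(V)+(n-2)\sum_{j\geq1}j^{n-3}\,h^1(V|_S(-j))\ .
$$
\end{Lem}

\begin{proof}
Put $f_p(j)=h^1(V_p(-j))$. A reflexive sheaf has depth at least two, so $f_p(j)=0$ for large $j$. For $p\geq3$, the sequences $0\to V_p(-j-1)\to V_p(-j)\to V_{p-1}(-j)\to0$ give
$$
h^0(V_{p-1})\leq h^0(V_p)+f_p(1)\ ,\qquad f_p(j)\leq\sum_{i\geq j}f_{p-1}(i)\ .
$$
The second inequality implies $\sum_jj^lf_p(j)\leq\sum_jj^{l+1}f_{p-1}(j)$ for every $l\geq0$. Hence
$$
f_p(1)\leq\sum_{j\geq1}f_{p-1}(j)\leq\sum_{j\geq1}j^{p-3}f_2(j)\ .
$$
Now sum over $p=3,\ldots,n$.
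\end{proof}

\subsection{Proof of Thm.\ \ref{T:main} (1)}

We may assume that $E$ is reflexive. Let $\pi:\widetilde X\to X$ be the universal cover, of degree $N=|\pi_1(X)|$. Set
$$
V=\End(\pi^\ast E)\ ,\qquad k=\Delta(E)/r\ .
$$
The sheaf $V$ is reflexive and polystable, of degree zero, and $q(V)=-N\Delta(E)$. Hence $e(V)=Nrk$.

We have $H^0(V)=\Hom(E,E\otimes\pi_\ast\OO)$. The sheaf $E\otimes\pi_\ast\OO$ is polystable of rank $Nr$, with the same slope as $E$. It has at most $N$ summands isomorphic to $E$, so $h^0(V)\leq N$. Since $r^2\geq N+1$,
\begin{equation}\label{E:simple}
r^2-h^0(V)\geq\frac{r^2}{N+1}\ .
\end{equation}

If $n=2$, then $V$ is locally free, and Cor.\ \ref{C:split} gives $r^2-h^0(V)\leq C_0N\Delta(E)$. Together with \eqref{E:simple}, this is the assertion.

Suppose $n\geq3$. We claim that
\begin{equation}\label{E:claim}
r\leq C(k+k^{n-1})\ .
\end{equation}
Apply Lemma \ref{L:slice} to $V$ on $\widetilde X$, with $Z$ the singular set of $\pi^\ast E$. Then $V|_S=\End(\pi^\ast E|_S)$ has energy at most $Crk$. If the hypothesis of Lemma \ref{L:line} fails, with $Ck$ in place of $k$, then $r\leq Ck$ and \eqref{E:claim} holds. Otherwise $V|_S$ has the form \eqref{E:decomp}, where by \eqref{E:end}
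$$
r-Ck\leq a\leq r\ ,\qquad e(G)=e(G^\ast)\leq Ck\ ,\qquad e(\End G)\leq Ck^2\ .
$$
We apply Prop.\ \ref{P:twists} to each summand of \eqref{E:decomp} \emph{separately}. The trivial summands contribute nothing, and we get
$$
\sum_{j\geq1}j^{n-3}\,h^1(V|_S(-j))\leq C\bigl(rk^{n-1}+k^{2n-2}\bigr)\ .
$$
On the other hand, $h^0(V|_S)\geq a^2\geq r^2-Crk$. By Lemma \ref{L:lift} and \eqref{E:simple},
$$
r^2\leq C\bigl(rk+rk^{n-1}+k^{2n-2}\bigr)\ ,
$$
which implies \eqref{E:claim}.

Since $r\geq1$, inequality \eqref{E:claim} bounds $k$ from below by a positive constant. Therefore $r\leq Ck^{n-1}$, and $\Delta(E)=rk\geq c\,r^{n/(n-1)}$.\qed

\subsection{Proof of Thm.\ \ref{T:main} (2) and (3)}

Let $X$ be projective. Fix a very ample line bundle $\OO(1)$ and a smooth hyperplane section $Y$. Both families of examples come from the classical operation of elementary transformation along $Y$.

\begin{Lem}\label{L:example}
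Let $U$ be a nonzero unitary flat bundle on $X$, and let $m\geq1$. Suppose that there is a map $\phi:U\to\OO_Y(m)$ which is nonzero on every nonzero flat subbundle. Then there is a stable reflexive sheaf $Q$ with
$$
\rk Q\geq C^{-1}\rk U\ ,\qquad\Delta(Q)\leq Cm\rk Q\ ,
$$
where $C$ does not depend on $U$, $m$ or $\phi$.
\end{Lem}

\begin{proof}
Let $B=\ker\phi$. The image of $\phi$ agrees with $\OO_Y(m)$ outside codimension two in $X$. Hence $\deg B=-d$, where $d=\int_Y\omega^{n-1}$, and $q(B)\geq-Cm$.

Every nonzero subsheaf $B'\subset B$ has negative degree. Otherwise $\deg B'=0$, and the saturation of $B'$ in $U$ is a flat subbundle $U'$ which agrees with $B'$ outside codimension two (cf.\ \cite[V.8]{Ko}). As $\OO_Y(m)$ has no subsheaves supported in codimension two, this would give $\phi(U')=0$.

Take a Harder-Narasimhan-Seshadri filtration $\{B_i\}$ of $B$. Its stable factors $Q_i$ all have negative degree, so the numbers $\deg B_i$ decrease strictly from $0$ to $-d$. Each line bundle $\det B_i$ has a nonzero map to a unitary flat bundle, namely an exterior power of $U$. So $-c_1(B_i)$ is represented by a closed positive current of mass at most $d$. Modulo torsion, only finitely many integral classes have this property. The number of factors is therefore at most a constant $C$, and one of them has rank at least $C^{-1}\rk U$.

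Finally, by \eqref{E:bog}, every factor satisfies
$$
\frac{\Delta(Q_i)}{\rk Q_i}\leq2e(Q_i)\leq2e(B)\leq\frac{2d^2}{\nu}+Cm\ .
$$
Let $Q$ be the double dual of a factor of largest rank.
\end{proof}

For part (2), let $U$ be the trivial bundle with fiber $H^0(\OO_Y(m))$, and let $\phi$ be the evaluation map. Then $r=\rk Q\geq C^{-1}m^{n-1}$, so $\Delta(Q)\leq Cmr\leq Cr^{n/(n-1)}$. Let $m\to\infty$.

For part (3), fix $m$ such that $K_Y^{-1}(m)$ is ample and $\chi(\OO_Y(m))>0$. Given a finite quotient of $\pi_1(X)$, let $U=\bigoplus U_i$ be the sum of the flat bundles attached to its irreducible representations, each taken once. The rank of $U$ is at least the square root of the order of the quotient. By Nakano vanishing and Riemann-Roch,
$$
h^0(U_i^\ast|_Y(m))=\rk(U_i)\,\chi(\OO_Y(m))>0\ .
$$
So there is a map $\phi$ which is nonzero on each $U_i$. Every flat subbundle of $U$ is a sum of some of the $U_i$, and Lemma \ref{L:example} applies. Since $m$ is fixed, this completes the proof of the Main Theorem.\qed

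\begin{Cor}\label{C:consequences}
Let $X$ be a projective manifold with finite fundamental group, and suppose that $\omega$ represents an integral class.
\begin{enumerate}
\item For each $k$, the stable reflexive sheaves of all ranks with $c_1=0$ and $\int_Xc_2\wedge\omega^{n-2}\leq k$ form a bounded family.
\item If $n=2$, there is $c>0$ such that every semistable sheaf $E$ of slope $\mu$, where $0<|\mu|<|\pi_1(X)|^{-1/2}$, satisfies $q(E)/\rk E\leq\mu^2/(2\nu)-c$.
\end{enumerate}
\end{Cor}

\begin{proof}
In (1), the Main Theorem gives $r\leq\max\{|\pi_1(X)|^{1/2},Ck^{n-1}\}$, and boundedness for fixed rank is Maruyama's theorem \cite{Ma}. In (2), degrees are integers, so each stable factor of $E$ has rank at least $1/|\mu|$. Apply the Main Theorem and \eqref{E:bog} to each factor, and add the results.
\end{proof}

The sheaf $\OO_X$ has $\mu=q=0$. Part (2) thus shows that the Le Potier function of $X$, which records the largest value of $q/\rk$ at each slope, is discontinuous at zero. This is the conjecture of \cite{FLZ} for these surfaces.

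\begin{Rem}
We have not estimated the constant $c$ in the Main Theorem. Projectivity is used in an essential way in Lemma \ref{L:slice}, and we do not know whether part (1) holds on nonprojective K\"ahler manifolds of dimension at least three.
\end{Rem}

\section{Sheaves of Small Slope on Threefolds}\label{S:three}

We now prove Thm.\ \ref{T:three}. The argument combines Cor.\ \ref{C:split} with an elementary transformation, as in the restriction theorems of Bogomolov and Langer \cite{La}. Inequalities of this type are transferred from a surface to a threefold by a different method in \cite{Li1,FKLR}.

\begin{proof}[Proof of Thm.\ \ref{T:three}]
Let $\omega$ represent $H$, so that $\nu=H^3$ and $q(E)=H\cdot\ch_2(E)$. Semistability is preserved by pull-back to the universal cover, so we may assume that $X$ is simply connected. By passing to the stable factors and their double duals, we may assume that $E$ is stable and reflexive. If $d=\deg E$ is zero, the assertion follows from \eqref{E:bog}. Dualizing if necessary, we assume $d>0$. Put $r=\rk E$ and $t=d/(r\nu)$, and take $\varepsilon\leq\nu$, so that $t\leq1$.

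Suppose that $q(E)>-Ad$. Then $e(E)=td-q(E)\leq(1+A)d$. Fix an integer $m\geq2A+1$ such that $mH$ is very ample. By Lemma \ref{L:slice} and Cor.\ \ref{C:split}, there is a smooth surface $S\in|mH|$ such that $E|_S$ has a trivial summand of rank
$$
a\geq r-C(1+A)d\ ,
$$
where $C$ depends only on $X$, $\omega$ and $m$. If $\varepsilon$ is small enough, then $a\geq r/2$.

Let $B$ be the kernel of the surjection $E\to\OO_S^{\oplus a}$. Since $E(-mH)\subset B\subset E$, every Harder-Narasimhan factor of $B$ has slope $\nu x$ with $t-m\leq x\leq t$. Consider the polynomial $p(x)=(x-t)(x-t+m)$ and the additive function
$$
\ell=2q+(m-2t)\deg+\,t(t-m)\,\nu\rk
$$
on coherent sheaves. By \eqref{E:bog}, a semistable sheaf $Q$ of slope $\nu x$ satisfies $\ell(Q)\leq\nu\rk(Q)\,p(x)$. As $p\leq0$ on $[t-m,t]$, it follows that $\ell(B)\leq0$. On the other hand,
$$
\ell(E)=2q(E)-td\ ,\qquad\ell(\OO_S)=\nu\bigl(p(0)-p(-m)\bigr)=-2\nu mt\ .
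$$
Since $\ell(B)=\ell(E)-a\,\ell(\OO_S)$ and $2a\nu t\geq d$, we conclude that
$$
2q(E)\leq td-2a\nu mt\leq(1-m)d\leq-2Ad\ .
$$
This is a contradiction.
\end{proof}

For real numbers $\alpha>0$ and $\beta$, write $\ch^\beta=\exp(-\beta H)\ch$. Recall from \cite{BMT} that \emph{tilt stability} is defined on the tilted category $\operatorname{Coh}^\beta(X)$ by the slope
$$
\frac{H\cdot\ch_2^\beta-\frac12\alpha^2H^3\ch_0}{H^2\cdot\ch_1^\beta}\ .
$$
The conjecture of \cite{BMT} bounds $\ch_3^\beta$ for tilt semistable objects. It is false in general, and a correction by a one-cycle was proposed in \cite{BMSZ}.

We use the following reduction from the preprint \cite{FKLR}, which builds on \cite{Li1}. Let $(X,H)$ be a polarized threefold with trivial canonical bundle and $H^1(\OO_X)=0$. Suppose that all stable sheaves of sufficiently small positive slope satisfy $H\cdot\ch_2<-\frac12H^2\cdot c_1$. Then the conclusion of the next corollary holds for $(X,H)$. Thm.\ \ref{T:three}, with $A=1$, supplies this hypothesis.

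\begin{Cor}\label{C:bmt}
Let $(X,H)$ be a polarized threefold with trivial canonical bundle and finite fundamental group. There is a real one-cycle $\Gamma$ with $\Gamma\cdot H\geq0$ such that, whenever $\alpha^2>(\beta-\lfloor\beta\rfloor)(\lfloor\beta\rfloor+1-\beta)$, every tilt semistable object $E$ of tilt slope zero satisfies
$$
\ch_3^\beta(E)\leq\frac{\alpha^2}{6}\,H^2\cdot\ch_1^\beta(E)+\Gamma\cdot\ch_1^\beta(E)\ .
$$
\end{Cor}

No other result of this paper depends on \cite{FKLR}. We note that the existence of Bridgeland stability conditions, which was the original purpose of such inequalities, has been established on all projective manifolds by Li \cite{Li2} using a different construction.

\end{document}
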